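# Non-negative quantum invariants and gapped boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract:** We consider unitary modular categories whose Reshetikhin–Turaev invariant is a non-negative real number on every closed oriented 3-manifold. We prove that such a category is a Drinfeld center and is equivalent to its reverse. Its invariant extends to a non-negative invariant of 3-manifolds with connected boundary. As a consequence, the phases of the Reshetikhin–Turaev invariants determine the Witt class of a unitary modular category.

## Introduction

A unitary modular category $\mathcal C$ defines an invariant $\tau(M)$ of closed oriented 3-manifolds. By the theorem of Turaev and Walker (see [T], [R]), $|\tau(M)|^2$ is the Turaev–Viro state sum of $\mathcal C$. More generally, the state sum of a spherical fusion category $\mathcal F$ is the invariant of its Drinfeld center $\mathcal Z(\mathcal F)$ [TV]. In physical language, centers are the theories which admit a gapped boundary. The phases of $\tau$ on certain lens spaces obstruct such boundaries [NSW]. Obstructions of this kind are complete for abelian theories [KKOSS], but not in general.

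The same phases occur in the study of the intrinsic sign problem. Hastings [H] and Smith, Golan and Ringel [SGR] found topological phases which cannot be realized with non-negative wave functions. Seo, You, Kim and Cho [SYKC] proposed the positivity of all higher Gauss sums as a test, and applied it to the known theories of rank at most 12. Their results led them to suggest that a theory without a sign problem must have a gapped boundary and a time reversal symmetry.

This article proves both statements when the absence of a sign problem is understood as

$$\tau(M)\ge 0\quad\text{for every closed oriented 3-manifold } M. \tag{1}$$

We show that (1) implies the existence of braided equivalences

$$\mathcal C\simeq\mathcal Z(\mathcal F)\qquad\text{and}\qquad \mathcal C\simeq\mathcal C^{\rm rev}. \tag{2}$$

Thus every non-negative unitary Reshetikhin–Turaev invariant is a Turaev–Viro invariant. Moreover, the boundary can be chosen so that non-negativity persists on manifolds with connected boundary (Theorem 3). Positivity of the Gauss sums alone does not imply (2), as we show by an example. Lattice Hamiltonians are not considered here.

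The proof starts by averaging over Heegaard splittings. Dymarsky and Shapere [DS] argued on physical grounds that such averages count gapped boundaries, and Romaidis and Runkel [RR] studied the invariant vectors which come from algebras. We need to go in the opposite direction, and we construct an algebra from a multiplicative invariant. The construction is in the spirit of the universal construction of [BHMV]. Its finiteness comes from comparing factorial with exponential growth, as in Deligne's work [D]. A non-negative multiplicative invariant is then found by a Positivstellensatz argument of Krivine's type.

The last section treats time reversal and the phases of $\tau$.

## 1 Definitions

**Modular categories.** Throughout, $\mathcal C$ is a unitary modular category with braiding $c$ and twist $\theta$. Sums over $X$ run over its simple objects. We put

$$d_X=\dim X,\qquad D=\Big(\sum_X d_X^2\Big)^{1/2},\qquad \omega=D^{-1}\sum_X d_X\,X .$$

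The Gauss sums are $p_n=\sum_X d_X^2\theta_X^n$, and the anomaly is $\kappa=p_1/D$.

Manifolds are compact, connected and oriented, and diffeomorphisms preserve orientation. If $M$ is given by surgery on a framed link $\ell$ with signature $\sigma$, then

$$\tau(M)=D^{-1}\kappa^{-\sigma}\langle \ell(\omega,\dots,\omega)\rangle .$$

We have $\tau(S^3)=D^{-1}$, $\tau(S^1\times S^2)=1$ and $\tau(M\# M')=D\,\tau(M)\tau(M')$. The invariant is multiplicative under the Deligne product $\boxtimes$. Passing to $\mathcal C^{\rm rev}$ conjugates it.

The twist has finite order $n$. Surgery on the $n$-framed unknot has invariant $\kappa^{-1}$, so (1) forces $\kappa=1$. *We assume $\kappa=1$ up to and including Theorem 4.*

**The TQFT.** We use the following properties of the anomaly-free unitary TQFT of $\mathcal C$ [T, Chapter IV].

The closed surface $\Sigma_g$ has a finite-dimensional Hilbert space $V_g$, with a unitary action $\rho$ of the mapping class group. A 3-manifold $N$ with boundary $\Sigma_g$, containing a colored ribbon graph $\Gamma$, has a vector $\tau(N,\Gamma)\in V_g$. Skein relations hold among these vectors, and coloring a framed knot by $\omega$ has the same effect as surgery on it. Reversing a cobordism replaces its operator by the adjoint. In particular,

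$$\langle\tau(N),\tau(N')\rangle=\tau(N\cup -N'). \tag{3}$$

**Algebras.** Let $A$ be a commutative algebra in $\mathcal C$ with $\operatorname{Hom}(\mathbf 1,A)=\mathbb C$ and $\theta_A=\mathrm{id}$. Suppose that the pairing $A\otimes A\to A\to\mathbf 1$ is non-degenerate. We shall use four known facts.

(A1) The $A$-modules form a spherical fusion category $\mathcal C_A$, so $A$ is a connected étale algebra in the sense of [DMNO]. The free module functor is pivotal, and $\dim_A P=\dim P/\dim A$. A module is *local* if its action is unchanged by the double braiding. The local modules form a modular category $\mathcal C_A^0$ of dimension $D^2/(\dim A)^2$, whose twist is that of $\mathcal C$. See [KO].

(A2) There are finitely many such $A$ up to isomorphism. Indeed, each is the internal End of a simple object in an indecomposable module category [O], and there are finitely many such module categories [ENO].

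(A3) A fusion subcategory $\mathcal P\subset\mathcal C_A^0$ with trivial twist is symmetric and has positive dimensions. It is therefore the representation category of a finite group [D], and

$$(\dim\mathcal P)^2\le\dim\mathcal C_A^0$$

by [Mü]. The algebra of functions on this group is a connected étale algebra in $\mathcal C_A^0$, and hence in $\mathcal C$ [DMNO, §3]. It contains each simple $P\in\mathcal P$ with multiplicity $\dim_AP$.

(A4) A connected étale algebra $L$ is *Lagrangian* if $\dim L=D$. In that case $\dim\mathcal C_L=D$, and the free module functor lifts to a braided equivalence $\mathcal C\simeq\mathcal Z(\mathcal C_L)$ [DMNO, §4].

**Characters.** In a commutative $\mathbb C$-algebra $S$ of countable dimension, an element $x$ killed by all homomorphisms $S\to\mathbb C$ is nilpotent. Otherwise $S[x^{-1}]$ has a maximal ideal, whose residue field has countable dimension and so equals $\mathbb C$. We refer to this as the Nullstellensatz.

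## 2 Boundary characters

**Definition.** Let $\mathcal V_g$ be the space of coinvariants of the mapping class group in $V_g$. A pair $(N,\Gamma)$ with connected boundary of genus $g$ has a class $[N,\Gamma]\in\mathcal V_g$, independent of the parametrization of $\partial N$.

The cobordism which attaches a 1-handle gives a map $V_g\otimes V_h\to V_{g+h}$. It descends to coinvariants, because every mapping class has a representative fixing a given disc. Hence $\mathcal V=\bigoplus_{g\geq 0}\mathcal V_g$ is a commutative algebra, graded by genus, whose product is the boundary connected sum $\natural$.

Let $u\in\mathcal V_1$ be the class of the empty solid torus, and $z_X$ the class of the solid torus with an $X$-colored core. Surgery on the core produces a solid torus again. Therefore

$$\sum_X d_X\,z_X=D\,u. \tag{4}$$

A *boundary character* is an algebra homomorphism $\chi:\mathcal V\to\mathbb C$ with $\chi(u)=1$.

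**Theorem 1.** *For every boundary character $\chi$ there is a Lagrangian algebra $L$ in $\mathcal C$ such that*

$$\chi(z_X)=\dim\operatorname{Hom}(X,L)\quad\text{for all simple } X.$$

*There are only finitely many boundary characters.*

**Proof:** We construct an algebra from skeins in handlebodies, pass to a finite quotient, and enlarge this quotient to a Lagrangian algebra.

*Step 1. The handlebody category.* A *box* of genus $g$ is a cube with $g$ one-handles attached to its back face. For $X,Y\in\mathcal C$, consider ribbon graphs in such boxes, with an $X$-colored end on the bottom face and a $Y$-colored end on the top face. Let $\mathcal H_g(X,Y)$ be their linear span, modulo skein relations in balls and diffeomorphisms fixing the five faces other than the back one.

This space is finite-dimensional. Indeed, the strands through each handle can be fused into one simply colored strand, and the rest of the graph lies in a ball.

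Stacking and juxtaposition of boxes make $\mathcal H=\bigoplus_g\mathcal H_g$ a linear monoidal category with the same objects as $\mathcal C$. Boxes of genus zero give a monoidal functor $\mathcal C\to\mathcal H$. A strand can be moved in front of any graph, so for $f\in\mathcal H(X,Y)$ we have

$$(f\otimes\mathrm{id}_W)\,c_{W,X}=c_{W,Y}\,(\mathrm{id}_W\otimes f). \tag{5}$$

The TQFT gives an algebra homomorphism $\mathcal H(\mathbf 1,\mathbf 1)\to\mathcal V$, through which we pull back $\chi$. We also write $u$ for the empty box of genus one.

Let $e_X\in\mathcal H_1(X,X)$ be an upward $X$-colored strand which runs once through a vertical handle. Its closure has class $z_X$. Lemma 2 below gives

$$e_Xe_X=e_X\otimes u, \tag{6}$$

$$(e_{X_1}\otimes\dots\otimes e_{X_n}\otimes a)\;\theta_{X_1\otimes\dots\otimes X_n\otimes Y}=e_{X_1}\otimes\dots\otimes e_{X_n}\otimes a \tag{7}$$

for all $n\ge0$ and $a\in\mathcal H(Y,\mathbf 1)$.

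Since $\mathcal C$ is semisimple, the functor $\mathcal H_g(-,\mathbf 1)$ is represented by an object $R_g$. Form the ind-object $R=\bigoplus_gR_g$, and let $\varepsilon$ denote the universal morphism to $\mathbf 1$ on each summand. The equation $\varepsilon m=\varepsilon\otimes\varepsilon$ defines a unital associative product $m$ on $R$. It is commutative by (5), and $\theta_R=\mathrm{id}$ by (7) with $n=0$.

By duality, $h\mapsto(\mathrm{id}_Y\otimes\varepsilon)h$ is a bijection

$$\operatorname{Hom}(X,Y\otimes R)\longrightarrow\mathcal H(X,Y). \tag{8}$$

It takes $(\mathrm{id}\otimes m)(h'\otimes\mathrm{id})h$ to the composite of the images of $h$ and $h'$. Equation (5) gives $\varepsilon\otimes\mathrm{id}_W=(\mathrm{id}_W\otimes\varepsilon)c_{W,R}^{-1}$. Hence (8) identifies $\mathcal H$ with the monoidal category of free $R$-modules.

*Step 2. A finite quotient.* Let $\mathfrak m=\ker\chi\subset\operatorname{Hom}(\mathbf 1,R)$. The functor $\operatorname{Hom}(\mathbf 1,-)$ is exact and preserves direct sums, so $\operatorname{Hom}(\mathbf 1,\mathfrak mR)=\mathfrak m$. Thus $\mathfrak mR$ is a proper ideal. Let $A$ be the quotient of $R$ by a maximal ideal containing it. Then $A$ is simple as an $A$-module, and $\operatorname{End}_A(A)=\operatorname{Hom}(\mathbf 1,A)=\mathbb C$.

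We claim that multiplication is an injective map

$$\operatorname{Hom}(X,A)\otimes\operatorname{Hom}(Y,A)\longrightarrow\operatorname{Hom}(X\otimes Y,A). \tag{9}$$

Let $f_1,\dots,f_n:X\to A$ be linearly independent. The maps $m(f_i\otimes\mathrm{id}_A)$ define a module map $\Psi:A^{\oplus n}\to X^*\otimes A$. A non-zero kernel would contain a copy of $A$, embedded by a non-zero vector $(\lambda_i)\in\mathbb C^n$. This would give $\sum\lambda_if_i=0$. So $\Psi$ is injective. If $\sum m(f_i\otimes g_i)=0$, then $\Psi$ kills $(g_i):Y\to A^{\oplus n}$, and all $g_i$ vanish. This proves the claim.

Put $U=\operatorname{Hom}(X,A)$. By (9), $U^{\otimes k}$ embeds in $\operatorname{Hom}(X^{\otimes k},A)$. As $A$ is commutative, braids act on this subspace by permuting the factors. If $\dim U\ge k$, braids representing the $k!$ different permutations are therefore linearly independent in $\operatorname{End}(X^{\otimes k})$. This gives

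$$k!\le\dim\operatorname{End}(X^{\otimes k})\le d_X^{2k},$$

which fails for large $k$. Hence $U$ is finite-dimensional, and $A$ is an object of $\mathcal C$.

The pairing $A\otimes A\to\mathbf 1$ defines a non-zero module map $A\to A^*$. It is injective because $A$ is simple, and so it is an isomorphism. Thus (A1)–(A3) apply to $A$. Extension of scalars gives a monoidal functor

$$\Phi:\mathcal H\to\mathcal C_A,\qquad \Phi(X)=X\otimes A,$$

which equals $\chi$ on $\mathcal H(\mathbf 1,\mathbf 1)$.

*Step 3. The Lagrangian algebra.* By (6), $\Phi(e_X)$ is an idempotent. Denote its image by $M_X$. Taking the trace gives $\dim_AM_X=\chi(z_X)$.

Let $E=e_{X_1}\otimes\dots\otimes e_{X_n}$. Under (8), the morphism $E\otimes\varepsilon$ corresponds to the endomorphism of the free $R$-module defined by $E$. So (7) with $a=\varepsilon$ gives $\Phi(E)\theta=\Phi(E)$. By naturality of $\theta$, the image

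$$M_{X_1}\otimes_A\dots\otimes_AM_{X_n}$$

of $\Phi(E)$ has trivial twist as an object of $\mathcal C$.

A module $P$ with trivial twist is local. Indeed, its action $\mu$ satisfies

$$\mu\,c_{A,P}\,c_{P,A}=\mu\,\theta_{P\otimes A}=\theta_P\,\mu=\mu .$$

Consequently the $M_X$ generate a fusion subcategory $\mathcal P\subset\mathcal C^0_A$ with trivial twist.

A simple $P\in\mathcal P$ occurs in $X\otimes A$ with multiplicity $\dim\operatorname{Hom}(X,P)$. Therefore

$$\chi(z_X)=\dim_AM_X\le\sum_P\dim_AP\cdot\dim\operatorname{Hom}(X,P). \tag{10}$$

Multiply by $d_X$ and sum over $X$. Using (4), (A1) and (A3), we obtain

$$D\le\sum_P\dim_AP\cdot\dim P=\dim A\cdot\dim\mathcal P\le D .$$

So equality holds here and in (10). The function algebra $L$ of (A3) has dimension $\dim A\cdot\dim\mathcal P=D$, and the right-hand side of (10) is $\dim\operatorname{Hom}(X,L)$. This proves the first assertion.

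*Step 4. Finiteness.* Equality in (10) means that $M_X$ is the sum of all isotypic components of $X\otimes A$ belonging to $\mathcal P$. There is only one idempotent with this image. Hence $A$ and $\mathcal P$ determine every $\Phi(e_X)$.

Fusing the strands in each handle shows that $\mathcal H$ is generated, as a linear monoidal category, by $\mathcal C$ and the $e_X$. Also, $\mathcal H(\mathbf 1,\mathbf 1)\to\mathcal V$ is onto, because graphs in a handlebody span $V_g$. Therefore $(A,\mathcal P)$ determines $\chi$. There are finitely many such pairs by (A2). $\square$

**Lemma 2.** *Relations (6) and (7) hold in $\mathcal H$.*

**Proof:** In $e_Xe_X$ one strand runs through two handles in succession. Slide the upper foot of the first handle along the strand, over the second handle. The strand now runs through the first handle only, and the second is empty. This is (6).

For (7), shrink $a$ into a small half-ball based on the back face and carrying all handles of $a$, so that only the $Y$-strand leaves it. Choose a disc in the back face which contains the base of this half-ball and the lower feet of the other $n$ handles, but none of their upper feet. Push its interior into the cube, in front of the half-ball.

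We obtain a properly embedded disc. It meets the graph exactly in the parallel strands $X_1,\dots,X_n,Y$ coming from the bottom face. The twist along this disc is a diffeomorphism fixing the five other faces, and it inserts a full twist into these strands. $\square$

## 3 Non-negative invariants

**Theorem 3.** *The following conditions are equivalent.*

*(a) $\tau(M)\ge0$ for every closed 3-manifold $M$.*

*(b) There is a boundary character $\chi$ with $\chi([N])\ge0$ for every 3-manifold $N$ with non-empty connected boundary.*

*If they hold, then $\mathcal C\simeq\mathcal Z(\mathcal F)$ for a spherical fusion category $\mathcal F$, and $\tau$ is the Turaev–Viro invariant of $\mathcal F$.*

**Proof:** If $N$ is a closed manifold $M$ with a ball removed, then $[N]=D\,\tau(M)\cdot1$. So (b) implies (a).

Assume (a). Let $v\in V_g$ be the vector of the empty handlebody. Let $G$ be the closure of the image of $\rho$ in the unitary group of $V_g$. Using Haar measure, define

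$$F_g(x)=\int_G\langle x,hv\rangle\,dh .$$

This functional is invariant, so it descends to $\mathcal V_g$. For $x=\tau(N)$ the integrand is non-negative on a dense subgroup by (3) and (a), and hence everywhere. For $x=v$ it is also positive near the identity. Thus

$$F_g([N])\ge0,\qquad F_g(u^g)>0. \tag{11}$$

Put $S=\mathcal V/(u-1)$. As a vector space, $S$ is the direct limit of the $\mathcal V_g$ under multiplication by $u$. Let $K\subset S$ consist of the linear combinations of the classes $[N]$ with non-negative real coefficients. It contains $1$ and is closed under sums and products. We claim that

$$0\notin 1+K. \tag{12}$$

Suppose that $1+\sum a_i[N_i]=0$ in $S$, where $a_i\ge0$ and $\partial N_i$ has genus $g_i$. For large $g$ we then have

$$u^g+\sum_i a_i\,u^{g-g_i}[N_i]=0\quad\text{in }\mathcal V_g .$$

Each $u^{g-g_i}[N_i]$ is the class of a manifold, so this contradicts (11).

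By Theorem 1, $S$ has finitely many characters $\chi_1,\dots,\chi_r$, where for the moment $r=0$ is allowed. Suppose that (b) fails. Then each $\chi_j$ takes a value $\zeta\notin[0,\infty)$ on some class $[N]$. The number $-1$ is a non-negative combination of powers of $\zeta$. Hence there is $k_j\in K$ with $\chi_j(k_j)=-1$.

The element $x=\prod_j(1+k_j)$ is killed by all characters of $S$, so it is nilpotent by the Nullstellensatz. But all powers of $x$ lie in $1+K$. This contradicts (12) and proves (b).

Theorem 1 now provides a Lagrangian algebra $L$, and (A4) gives $\mathcal C\simeq\mathcal Z(\mathcal F)$ with $\mathcal F=\mathcal C_L$. Dimensions are positive on both sides, so the equivalence preserves the twists. The last assertion follows from [TV]. $\square$

**Remark.** It is enough to check (a) on hyperbolic manifolds. Suppose that (a) fails for a manifold with a Heegaard splitting of genus $g\ge2$. Then $\langle v,hv\rangle\notin[0,\infty)$ on a non-empty open subset of $G$. The image of a lazy simple random walk on the mapping class group equidistributes in $G$ by the Kawada–Itô theorem. The corresponding Heegaard splittings are hyperbolic with probability tending to one [Ma].

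## 4 Time reversal and phases

**Theorem 4.** *If $\tau(M)$ is real for every closed $M$, then $\mathcal C\simeq\mathcal C^{\rm rev}$ as braided categories. In particular, (1) implies (2).*

**Proof:** Let $V_g^0\subset V_g$ be the span of the vectors $\tau(N)$ of manifolds without graphs. It is preserved by the operators of cobordisms without graphs and by their adjoints. Hence these operators preserve the orthogonal complements as well.

Since the numbers (3) are real, the formula

$$b_g(\tau(N),\tau(N'))=\tau(N\cup-N')$$

defines a symmetric complex bilinear form on $V_g^0$. Extend it by zero on the orthogonal complement. It is then an invariant functional on $V_g\otimes V_g$, which is the TQFT space of $\mathcal C\boxtimes\mathcal C$.

Let $T_0$ be the standard solid torus, and let $T_1$ be obtained from it by surgery on the $0$-framed core. Boundary connected sum with $T_i$ defines an operator $j_i:V_{g-1}\to V_g$. We have

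$$b_g(j_ix,\,j_ky)=D\,\tau(T_i\cup-T_k)\;b_{g-1}(x,y). \tag{13}$$

For $x,y\in V^0_{g-1}$ this is the connected sum formula. If $x$ or $y$ is orthogonal to $V^0_{g-1}$, both sides vanish.

Let $\mathcal V'$ be the algebra of Section 2 for $\mathcal C\boxtimes\mathcal C$. In degree one it contains the classes

$$u=\tau(T_0)\otimes\tau(T_0),\qquad s=\tau(T_1)\otimes\tau(T_0),\qquad t=\tau(T_0)\otimes\tau(T_1).$$

Now $T_0\cup-T_0=S^1\times S^2$ and $T_1\cup-T_0=S^3$. By (13), the functionals $b_g$ vanish on the homogeneous ideal $J=(Ds-u,\;Dt-u)$. On the other hand, $b_g(u^g)=D^{g-1}$. So $u$ is not nilpotent in $\mathcal V'/J$.

By the Nullstellensatz, some character of $\mathcal V'/J$ does not vanish on $u$. Rescaling it by means of the grading, we get a boundary character with $\chi(s)=\chi(t)=D^{-1}$. Let $L\in\mathcal C\boxtimes\mathcal C$ be its Lagrangian algebra. Theorem 1 gives

$$1=D\chi(s)=\sum_Xd_X\dim\operatorname{Hom}(X\boxtimes\mathbf 1,L).$$

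Thus $L$ has no summand $X\boxtimes\mathbf 1$ with $X\ne\mathbf 1$.

It follows that the free module functor from the first factor to $\mathcal F=(\mathcal C\boxtimes\mathcal C)_L$ is fully faithful. Both categories have dimension $D^2$, so it is a tensor equivalence. By (A4) we obtain a braided equivalence $\mathcal C\boxtimes\mathcal C\simeq\mathcal Z(\mathcal C)$ which takes the first factor to the standard copy of $\mathcal C$. The second factor goes to the centralizer of this copy, which is $\mathcal C^{\rm rev}$ [Mü]. $\square$

**Witt classes.** We now drop the assumption $\kappa=1$. Recall that $\mathcal C$ and $\mathcal D$ are Witt equivalent if $\mathcal C\boxtimes\mathcal D^{\rm rev}$ is a Drinfeld center [DMNO].

**Corollary 5.** *Let $\mathcal C$ and $\mathcal D$ be unitary modular categories. Suppose that $\tau_{\mathcal C}(M)$ and $\tau_{\mathcal D}(M)$ have the same phase whenever both are non-zero. Then $\mathcal C$ and $\mathcal D$ are Witt equivalent.*

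**Proof:** The category $\mathcal C\boxtimes\mathcal D^{\rm rev}$ satisfies (1). $\square$

**Corollary 6.** *If the Witt class of $\mathcal C$ has infinite order, the phases of the non-zero values of $\tau$ are dense in the unit circle.*

**Proof:** Connected sum and orientation reversal make these phases a subgroup of the circle. If it is not dense, it has finite order $k$. Then $\mathcal C^{\boxtimes k}$ satisfies (1), so it is a center. $\square$

**Examples.** The Gauss sums cannot replace condition (1). For the Fibonacci category,

$$p_n=1+\varphi^2e^{4\pi i n/5},\qquad \varphi=\tfrac{1+\sqrt5}{2},$$

and the argument of $p_n$ is $0$, $\pm3\pi/10$ or $\pm7\pi/10$. So all Gauss sums of its twentieth Deligne power are positive. This power has no non-trivial connected étale algebra [BD], and is therefore not a center. By Theorem 3 and the remark after it, (1) fails on some hyperbolic manifold.

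The conditions (2) alone do not imply (1). Take the pointed category on $\mathbb Z/25$ with $\theta_x=e^{2\pi ix^2/25}$. The subgroup generated by $5$ is Lagrangian, and multiplication by $7$ inverts the twist. However, surgery on the $10$-framed unknot has invariant $-1/\sqrt5$.

We do not know whether the fusion category $\mathcal F$ in Theorem 3 can always be chosen braided, as it is in the Turaev–Walker theorem.
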